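\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cp}{\mathbb{CP}}
\newcommand{\G}{\Gamma}
\newcommand{\ball}{\mathbb B}

\begin{document}

\title[Non-rational singularities and rational homology disk fillings]
{Non-rational weighted homogeneous singularities and rational homology disk fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Bhupal--Stipsicz classification of star-shaped graphs with
symplectic rational homology disk fillings to a class of graphs with central
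framing $-2$. Exactly three new graphs appear, which answers their question
about this framing affirmatively. We also find infinitely many new graphs with
three legs, among them those of the Brieskorn spheres $\Sigma(2,3,7)$ and
$\Sigma(2,3,13)$. None of the new graphs is rational. The fillings come from
affine surfaces with cusp singularities, and the obstructions come from cyclic
covers.
\end{abstract}
\maketitle

\section{Introduction}

Let $\G$ be the resolution graph of a normal complex surface singularity. The
link $Y_\G$ carries the Milnor fillable contact structure $\xi_\G$, which
depends only on $\G$ \cite{CNP}. A smoothing whose Milnor fibre is a rational
homology disk ($\Q$HD) gives a symplectic $\Q$HD filling of $(Y_\G,\xi_\G)$,
and such fillings are the input of the symplectic rational blow-down. Only
rational singularities have $\Q$HD smoothings. Their graphs were strongly
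restricted by Stipsicz, Szab\'o and Wahl \cite{SSW}, and the star-shaped ones
were classified by Bhupal and Stipsicz \cite{BS}. Those with three and four
legs form the lists $\mathcal{QHD}^3$ and $\mathcal{QHD}^4$ of
\cite[Figures 1 and 2]{BS}. Wahl's conjecture that every singularity with a
$\Q$HD smoothing is weighted homogeneous has recently been proved
\cite{BPSS,PS}.

Less is known about fillings. Beke, Plamenevskaya and Starkston \cite{BPS}
found Stein $\Q$HD fillings for some rational singularities which are not
weighted homogeneous. For star-shaped graphs, on the other hand, fillings and
smoothings have been expected to give the same list. For at least four legs
and central framing less than $-2$ this is \cite[Theorem 1.6]{BS}. Whether a
filling can exist when the central framing is $-2$ was left open in
\cite[Remarks 1.7(a)]{BS}. Etnyre, Ozbagci and Tosun
\cite[Conjecture 1.17]{EOT} conjectured that no further star-shaped graph
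occurs. We show that further graphs do occur.

We write $\G=(b;r_1,\dots,r_s)$ for the star-shaped tree of spheres with
central framing $-b$ whose $i$th leg, read from the centre, has framings
$-b_1,\dots,-b_u$, where $r_i=[b_1,\dots,b_u]=b_1-1/(b_2-\cdots)$ and all
$b_j\ge2$. The tree is negative definite when $\deg\G=b-\sum1/r_i$ is positive,
and \emph{minimal} when $b\geq 2$. An \emph{exact} filling is a Liouville domain
with the given contact boundary. Throughout the paper
\[
(a_1,a_2,a_3;d)\in\{(2,3,6;1),\ (2,4,4;2),\ (3,3,3;3)\},\qquad k=a_3 .
\]

\begin{defn}
Let $\G_d=(2;a_1,a_2,a_3,d+1)$, that is,
\[
\G_1=(2;2,3,6,2),\qquad \G_2=(2;2,4,4,3),\qquad \G_3=(2;3,3,3,4).
\]
A star-shaped tree with central framing $-2$ is \emph{residual} if some leg
with at least two vertices begins with a $(-2)$-vertex, or if it is the graph
$(2;2,3,6,\frac73)$.
\end{defn}

\begin{thm}\label{t:four}
Let $\G$ be a minimal, negative definite, star-shaped tree with at least four
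legs which is not residual. The following are equivalent.
\begin{enumerate}
\item $(Y_\G,\xi_\G)$ has an exact $\Q$HD filling.
\item $(Y_\G,\xi_\G)$ has a weak symplectic $\Q$HD filling.
\item $\G\in\mathcal{QHD}^4\cup\{\G_1,\G_2,\G_3\}$.
\end{enumerate}
For $\G_1,\G_2,\G_3$ there is neither a Stein $\Q$HD filling nor a $\Q$HD
smoothing.
\end{thm}

With three legs the new examples form infinite families.

\begin{defn}
For $p\ge1$ let
$\displaystyle\Theta_{d,p}=\Bigl(1;\,a_1,\,a_2,\,k+\frac{dp^2}{dp^2-dp+1}\Bigr)$.
\end{defn}

\begin{thm}\label{t:three}
\begin{enumerate}
\item If $\G$ is one of the graphs $\Theta_{d,p}$, or $(1;4,4,4)$, or
$(1;2,3,\frac{13}2)$, then $(Y_\G,\xi_\G)$ has an exact $\Q$HD filling. In
particular this holds for the Milnor fillable contact structures on
$\Sigma(2,3,7)$ and $\Sigma(2,3,13)$.
\item Let $\G=(1;\alpha_1,\alpha_2,\alpha_3)$ be negative definite, with
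integers $\alpha_1\le\alpha_2\le\alpha_3$. Then $(Y_\G,\xi_\G)$ has a weak
symplectic $\Q$HD filling if and only if $(\alpha_1,\alpha_2,\alpha_3)$ is
$(2,3,7)$, $(2,4,6)$, $(3,3,6)$ or $(4,4,4)$. It never has a Stein $\Q$HD
filling.
\end{enumerate}
\end{thm}

\begin{rems}
{\bf (a)} For central framing less than $-2$, Theorem~\ref{t:four} is
\cite[Theorem 1.6]{BS}, which we use and do not reprove. The new part is
central framing $-2$. We do not classify the residual graphs.

{\bf (b)} A rational star-shaped graph has $b\ge s-1$, whereas all the new
graphs have $b=s-2$. They are therefore not rational, and they disprove
\cite[Conjecture 1.17]{EOT}.

{\bf (c)} In \cite[Theorem 1.4]{BS} the equivalence of $\Q$HD fillings and
$\Q$HD smoothings is stated for every minimal good resolution graph with three
legs. The proof relies on a theorem of \cite{SSW} about graphs without
$(-1)$-vertices. Theorem~\ref{t:three} shows that the hypothesis $b\ge2$ has to
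be included in the symplectic part of that statement. The classification of
smoothings is not affected.

{\bf (d)} Alfieri, Cavallo and Matkovi\v c \cite{ACM} excluded $\Q$HD fillings
of the Milnor fillable structure on all Brieskorn spheres except
$\Sigma(3,4,5)$, $\Sigma(2,5,7)$ and $\Sigma(2,3,6n+1)$.
Theorem~\ref{t:three} settles two of these cases. It disproves the generalized
form of Gompf's conjecture stated in \cite{Ca}, that no Brieskorn sphere has a
symplectic $\Q$HD filling. It does not bear on Gompf's original conjecture
about pseudoconvex domains in $\C^2$. Stein fillings of $\Sigma(2,3,7)$ were
studied in \cite{EG}.
\end{rems}

The constructions start from Pinkham's deformations of negative weight
\cite{Pi}, as in \cite{SSW,BS}, but we allow the general fibre to have certain
cusp singularities. The smooth part of the fibre is then completed
symplectically by inserting a closed non-orientable 3-manifold in place of each
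cusp. The local model is a free $\Z/2$-quotient of a Liouville domain of Geiges
\cite{Ge} and Mitsumatsu \cite{Mi}. It is a symplectic relative of the half
Inoue surfaces \cite{In} and of the Lagrangian torus bundles over a M\"obius
band which occur in almost toric Enriques surfaces \cite{LS}. For the contact
geometry of cusp links and for other strong fillings of them, see Kasuya
\cite{Ka} and Kasuya--Oba \cite{KO}.

For the obstruction we glue a hypothetical filling to the compactifying
divisor, following \cite{BS}. The $(+1)$-sphere used there is not available
when the central framing is $-2$. Instead we find a $(-1)$-sphere by
Seiberg--Witten theory, and compute the intersections of its lifts in a cyclic
cover, in the spirit of Casson and Gordon.

Section~\ref{s:prelim} collects the tools and proves a criterion for the
existence of exact $\Q$HD fillings. Theorem~\ref{t:three} is proved in
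Section~\ref{s:three}, and Theorem~\ref{t:four} in Section~\ref{s:four}.

\section{Preliminaries}\label{s:prelim}

\subsection{Symplectic geometric preliminaries}
We use the following consequences of Seiberg--Witten theory. Homology and
cohomology are identified by Poincar\'e duality.

\begin{thm}\label{t:sw}
Let $(Z,\omega)$ be a closed connected symplectic $4$-manifold with canonical
class $K$.
\begin{enumerate}
\item {\rm(\cite{Ta,LL})} Suppose that $b_2^+=1$ and $b_1=0$, and let $J$ be a
compatible almost complex structure. If $e\in H_2(Z;\Z)$ satisfies
$e^2\ge K\cdot e$, then $e$ or $K-e$ is a sum (possibly empty) of classes of
irreducible $J$-holomorphic curves.
\item {\rm(\cite{Ta,Liu})} If $K\cdot[\omega]<0$, then $b_2^+=1$ and $Z$ is a
rational or ruled symplectic manifold, possibly blown up.
\item {\rm(\cite{Ba,Li})} If $K$ is torsion, then $Z$ has the Betti numbers of
a K3 surface, an Enriques surface or a torus bundle over the torus. In
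particular, $\chi(Z)>0$ implies $b_1(Z)=0$.
\end{enumerate}
\end{thm}

\subsection{The families $\mathcal A$, $\mathcal B$ and $\mathcal C$}
Take the graph $(1;a_1,a_2,a_3)$. Perform finitely many blow-ups, each either
at the current $(-1)$-vertex or at an edge incident to it. Then change the
framing $-1$ to $-(d+1)$. For $d=3,2,1$ the resulting graphs form the families
$\mathcal A,\mathcal B,\mathcal C$, respectively. We need the following case of
the main theorem of \cite{SSW}; see also \cite[Theorem 2.7]{BS}.

\begin{thm}\label{t:ssw}
Let $\G$ be a minimal negative definite tree with a vertex of valency at least
four. If $(Y_\G,\xi_\G)$ has a weak symplectic $\Q$HD filling, then
$\G\in\mathcal A\cup\mathcal B\cup\mathcal C$.
\end{thm}

\subsection{The compactifying divisor}\label{ss:cap}
The dual $\G'$ of a negative definite graph $\G=(b;r_1,\dots,r_s)$ has central
framing $b-s$ and legs $r_i'=r_i/(r_i-1)$. Inserting a $(-2)$-vertex at the
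beginning of the $i$th leg of $\G'$ corresponds to replacing $r_i$ by $r_i+1$.

A weak $\Q$HD filling of $(Y_\G,\xi_\G)$ can be deformed to a strong one and
glued to a K\"ahler neighbourhood of a configuration $B$ of rational curves
with graph $\G'$ \cite[Section 2.3]{BS}. The result is a closed symplectic
manifold $Z$ with $b_1=0$ and $b_2^+=1$, in which the components of $B$ form a
basis of $H_2(Z;\Q)$. If $|\G'|$ is the number of vertices of $\G'$, then
\begin{equation}\label{e:K2}
K^2=10-|\G'|.
\end{equation}

\begin{lem}\label{l:stein}
Suppose that all framings of $\G'$ equal $-2$. If $(Y_\G,\xi_\G)$ has a weak
symplectic $\Q$HD filling, then $|\G'|=10$, and the filling is not Stein.
\end{lem}

\begin{proof}
By adjunction $K$ vanishes on every component of $B$, so it is torsion. By
\eqref{e:K2} we get $|\G'|=10$, and $Z$ has signature $-8$. If the filling were
Stein, $Z$ would be built from a neighbourhood of $B$ with handles of index at
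least two. It would then be simply connected with $K=0$, hence spin,
contradicting Rokhlin's theorem.
\end{proof}

\subsection{Cusp singularities and exact fillings}
An \emph{odd cycle} in a smooth complex surface is either a rational curve with
one node and self-intersection $-1$ (we then put $m=1$), or a cycle of $m$
smooth rational $(-3)$-curves, where $m\ge3$ is odd. An odd cycle is negative
definite and contracts to a cusp singularity, which we call an \emph{odd cusp}.

Let $\varepsilon=(1+\sqrt5)/2$ and $\eta=\varepsilon^m$. Embed
$M=\Z[\varepsilon]$ as a lattice in $\R^2$ by its two real embeddings. Since
$m$ is odd, the Galois conjugate of $\eta$ is $-1/\eta$. By Hirzebruch's
resolution \cite[\S2]{Hi} and the tautness of cusps \cite{La}, the odd cusp has
a basis of punctured neighbourhoods
\[
\{(z_1,z_2)\in\mathbb H\times\mathbb H:\ y_1y_2>C\}\big/
\bigl(M\rtimes\langle\eta^2\rangle\bigr),\qquad z_j=x_j+iy_j .
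\]
Here $M$ acts by translations and $\eta^2$ by
$(z_1,z_2)\mapsto(\eta^2z_1,\eta^{-2}z_2)$. For a strictly plurisubharmonic
function $\rho$ we write $\lambda_\rho=-d\rho\circ J$, so that $d\lambda_\rho$
is symplectic.

\begin{lem}\label{l:cusp}
Let $w$ be an odd cusp of a complex surface $X\subset\C^n$. There is a compact
$4$-manifold $V$ with connected boundary, which is an interval bundle over a
closed $3$-manifold $V_0\subset V$, such that $V\setminus V_0$ is identified
with a punctured neighbourhood of $w$. After a modification in an arbitrarily
small neighbourhood of $w$, the form $\lambda_{|z|^2}$ on $X\setminus\{w\}$
extends across $V_0$ as a primitive of a symplectic form.
\end{lem}

\begin{proof}
The function $\rho=1/(y_1y_2)$ is invariant, tends to $0$ at $w$, and has
positive definite Hessian in $(y_1,y_2)$. It is therefore strictly
plurisubharmonic, and
\[
\lambda_\rho=q_1\,dx_1+q_2\,dx_2,\qquad
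q_1=\frac1{y_1^2y_2},\quad q_2=\frac1{y_1y_2^2},\quad q_1q_2=\rho^3 .
\]
The map $(y_1,y_2)\mapsto(q_1,q_2)$ is a diffeomorphism of the positive
quadrant. Let $M\rtimes\langle\eta\rangle$ act on $\{(x,q)\in\R^4: q_1>0\}$,
with $M$ translating $x$ and with
\[
\eta\cdot(x_1,x_2,q_1,q_2)=(\eta x_1,\,-x_2/\eta,\,q_1/\eta,\,-\eta q_2).
\]
This action is free and properly discontinuous, and it preserves
$q_1dx_1+q_2dx_2$. The element $\eta$ changes the sign of $q_1q_2$, and on
$\{q_2>0\}$ the subgroup $M\rtimes\langle\eta^2\rangle$ acts as it does on
$\mathbb H\times\mathbb H$. For small $\delta>0$ put
\[
V=\{|q_1q_2|\le\delta\}/(M\rtimes\langle\eta\rangle),\qquad
V_0=\{q_2=0\}/(M\rtimes\langle\eta\rangle).
\]
Then $V_0$ is a torus bundle over the circle, $V$ is a twisted interval bundle
over it, and $V\setminus V_0$ is the punctured neighbourhood
$\{\rho^3\le\delta\}$. The form $\lambda_\rho$ extends over $V$, and its
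differential $dq_1\wedge dx_1+dq_2\wedge dx_2$ is symplectic.

It remains to pass from $\lambda_{|z|^2}$ to a multiple of $\lambda_\rho$. The
difference $\lambda_{|z|^2}-\lambda_{|z-w|^2}$ is exact on $\C^n$. Adding the
differential of a function supported near $w$, we may thus assume that our form
is $\lambda_{|z-w|^2}$ on a small closed ball around $w$. For small $\kappa>0$
the function $\kappa(1+\rho)$ is smaller than $|z-w|^2$ near the boundary of
this ball and larger near $w$. A regularized maximum $\varphi$ of the two
functions is strictly plurisubharmonic. The form $\lambda_\varphi$ equals
$\lambda_{|z-w|^2}$ near the boundary of the ball and $\kappa\lambda_\rho$
near $w$.
\end{proof}

\begin{prop}\label{p:crit}
Let $\G$ be a negative definite star-shaped tree. Suppose that a smooth
projective rational surface $R$ contains a normal crossing configuration $B$ of
smooth rational curves with graph $\G'$, and a disjoint union $N$ of odd cycles
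with $N\cap B=\emptyset$. If $B\cup N$ has $b_2(R)$ irreducible components,
then $(Y_\G,\xi_\G)$ has an exact $\Q$HD filling.
\end{prop}

\begin{proof}
{\bf Step 1: an ample curve.} Contract $N$ and the legs of $B$. We obtain a
normal compact surface $\bar R$, in which the image $\bar S$ of the central
curve is $\Q$-Cartier and $\bar S^2=b-s+\sum1/r_i'=\deg\G>0$. In particular the
intersection form of $B\cup N$ is nondegenerate, so its components form a basis
of $H_2(R;\Q)$.

An irreducible curve disjoint from $B$ is then homologous to a combination of
the components of $N$. If it were not one of them, it would meet each of them
nonnegatively. By negative definiteness all its coefficients would be
nonpositive, which is impossible on a projective surface. Hence $\bar S$ has
positive degree on every curve of $\bar R$, and it is ample by Grauert's
criterion \cite{Gr}.

{\bf Step 2: the boundary.} As in \cite{Pi}, consider the cone
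\[
\mathcal X=\operatorname{Spec}\bigoplus_{j\ge0}H^0(\bar R,\mathcal O(j\bar S))
\]
and the function $f$ of degree one given by the tautological section of
$\mathcal O(\bar S)$. Put $X_\tau=f^{-1}(\tau)$. For $\tau\ne0$ we have
$X_\tau\cong\bar R\setminus\bar S$, and the singular points of this surface are
odd cusps.

Near a point of $\bar S$ the pair $(\bar R,\bar S)$ has the form
$(\C^2,\{v=0\})/\mu_\alpha$, where $\alpha\geq1$ and $\mu_\alpha$ acts
diagonally and freely off the origin. Over this chart
$\mathcal X\setminus\{0\}$ is $(\C^2\times\C^*)/\mu_\alpha$, where $f/v$ is the
coordinate on $\C^*$ (see \cite{De}). This action is free. Thus along
$X_0\setminus\{0\}$ the space $\mathcal X$ is smooth and $f$ is a submersion.
Moreover the normalization of $X_0$ is obtained by contracting the zero section
in the orbifold conormal bundle of $\bar S$. Resolving the orbifold normal
bundle gives the graph $\G'$, so resolving its dual gives $\G$. The
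normalization of $X_0$ is therefore a weighted homogeneous singularity with
graph $\G$.

Embed $\mathcal X$ in $\C^n$ by homogeneous generators, and let $\ball$ be the
closed unit ball. The function $|z|^2$ is strictly plurisubharmonic on
$X_0\setminus\{0\}$ and has positive derivative along the $\R_+$-orbits. The
same holds for the squared norm of a homogeneous embedding of the
normalization, and for convex combinations of the two. By Gray's theorem,
$X_0\cap\partial\ball$ with its complex tangencies is $(Y_\G,\xi_\G)$. The same
is then true of $X_\tau\cap\partial\ball$ for small $\tau>0$.

The $\R_+$-action identifies $X_\tau\setminus\operatorname{int}\ball$ with
\[
\bigcup_{0<\tau'\le\tau}(X_{\tau'}\cap\partial\ball)\cong Y_\G\times(0,\tau].
\]
So this part of $X_\tau$ is a collar, and all cusps lie inside $\ball$. Applying
Lemma~\ref{l:cusp} at each cusp of $X_\tau\cap\ball$, we get an exact filling
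$W$ of $(Y_\G,\xi_\G)$.

{\bf Step 3: homology.} We use rational coefficients. Let $R^\circ$ be the
complement of a regular neighbourhood of $N$. Let $Z$ be the closed oriented
manifold obtained by gluing the manifolds $V$ to $R^\circ$, one for each cycle.
The interior of $W$ is diffeomorphic to $Z\setminus B$.

The map $H_2(R)\to H_2(R,R^\circ)=H^2(N)$ is onto and $H_1(R)=0$, so
$H_1(R^\circ)=0$. Each $\partial V$ is a connected double cover of $V_0$, so
$H_1(\partial V)\to H_1(V)$ is onto. Hence $b_1(Z)=b_3(Z)=0$. Since $\chi(V)=0$
and $\chi(N)$ is the number of irreducible components of $N$, we get
$b_2(Z)=|\G'|$. The intersection form of $B$ is nondegenerate, so
$H^i(Z)\to H^i(B)$ is an isomorphism for $i\le3$. Therefore
$H_i(Z\setminus B)\cong H^{4-i}(Z,B)=0$ for $i>0$.
\end{proof}

\section{Small Seifert singularities}\label{s:three}

Let $\Phi_d$ be the star-shaped configuration of $(-2)$-spheres with legs of
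lengths $a_1-1$, $a_2-1$, $a_3-1$. For $d=1,2,3$ this is the Kodaira fibre
$II^*$, $III^*$, $IV^*$. It has $10-d$ components. The central component has
multiplicity $k$, and the last component of the $i$th leg has multiplicity
$k/a_i$.

By \cite{MP} there is a rational elliptic surface $P_d$ with a section $O$ whose
singular fibres are $\Phi_d$, $I_d$ and $I_1$. Here $b_2(P_d)=10$ and $O^2=-1$.
The section meets $\Phi_d$ in a component of multiplicity one, which we may take
to be the end of the third leg.

\subsection{The graphs $\Theta_{d,p}$}

\begin{prop}\label{p:theta}
The hypothesis of Proposition~\ref{p:crit} holds for $\Theta_{d,p}$.
\end{prop}

\begin{proof}
Blow up the point of $P_d$ where $O$ meets the fibre $I_1$. This fibre becomes
an odd cycle $N$, and $O$ becomes a $(-2)$-curve disjoint from $N$. Let
$G_1,\dots,G_d$ be the components of the fibre $I_d$ in cyclic order, with $O$
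meeting $G_1$.

If $p=1$, take the chain $G_1,\dots,G_{d-1}$. If $p\ge2$, blow up a node joining
$G_d$ to $G_1$. Then blow up $p-2$ more times, always where the newest
exceptional curve meets the same branch of $G_1$. Take the chain formed by
$G_1,\dots,G_d$ and all these exceptional curves except the last. Its continued
fraction is $[p+2,2^{p-2}]$ for $d=1$ and $[p+1,2^{d-2},3,2^{p-2}]$ for
$d\ge2$, where exponents denote repetition. In all cases the chain has $d+p-2$
components and represents $dp^2/(dp-1)$, with $1/0$ standing for the empty
chain.

Let $B$ be the union of $\Phi_d$, $O$ and this chain. Its third leg consists of
$k$ curves of square $-2$ followed by the chain, and is therefore dual to
$k+dp^2/(dp^2-dp+1)$. So $B$ has graph $\Theta_{d,p}'$. It has $9+p$
components, and the blown-up surface has $b_2=10+p$.
\end{proof}

\subsection{Two further graphs}

\begin{prop}\label{p:two}
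The hypothesis of Proposition~\ref{p:crit} holds for $(1;2,3,\frac{13}2)$ and
for $(1;4,4,4)$.
\end{prop}

\begin{proof}
In $P_1$ blow up the two points where $O$ meets the nodal fibres. This gives two
odd cycles, and $O^2=-3$. The configuration $B=\Phi_1\cup O$ has ten components,
and its third leg $[2^5,3]$ is dual to $\frac{13}2$. The surface has $b_2=12$,
as required.

For the second graph take four general lines $S,N_1,N_2,N_3$ in $\cp^2$. For
each $i$ blow up $S\cap N_i$, and then three more times the point where the
newest exceptional curve meets $N_i$. The $N_i$ become an odd cycle of three
$(-3)$-curves. The curve $S$ becomes a $(-2)$-curve with three legs $[2,2,2]$,
which is the dual of $(1;4,4,4)$. Here $b_2=13=10+3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:three}]
Part (1) follows from Propositions~\ref{p:crit}, \ref{p:theta} and~\ref{p:two}.
The graphs of $\Sigma(2,3,7)$ and $\Sigma(2,3,13)$ are
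$\Theta_{1,1}=(1;2,3,7)$ and $(1;2,3,\frac{13}2)$.

In part (2) the dual graph consists of $\alpha_1+\alpha_2+\alpha_3-2$ vertices
of framing $-2$. By Lemma~\ref{l:stein} there is no Stein $\Q$HD filling, and a
weak one requires $\sum\alpha_i=12$. The negative definite triples with this
sum are
\[
(2,3,7),\ (2,4,6),\ (2,5,5),\ (3,3,6),\ (3,4,5),\ (4,4,4).
\]
The orders of $H_1(Y_\G;\Z)$ are $1,4,5,9,13,16$. For the boundary of a $\Q$HD
this order is a square. The four remaining graphs are $\Theta_{1,1}$,
$\Theta_{2,1}$, $\Theta_{3,1}$ and $(1;4,4,4)$, and part (1) applies to them.
\end{proof}

\section{Spherical Seifert singularities}\label{s:four}

\subsection{The graphs $\G_1$, $\G_2$ and $\G_3$}

\begin{lem}\label{l:dp}
For $d=1,2,3$ there is a smooth projective rational surface with $b_2=10-d$
which contains the following curves:
\begin{itemize}
\item three disjoint chains of $(-2)$-curves, of lengths $a_1-1$, $a_2-1$,
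$a_3-1$;
\item a smooth rational curve $S$ with $S^2=d-2$ which meets each chain once,
transversely and in an end component;
\item a rational curve $N$ with one node and $N^2=d$ which is disjoint from the
chains and meets $S$ only at one smooth point of $N$, with multiplicity $d$.
\end{itemize}
\end{lem}

\begin{proof}
{\bf Case $d=1$.} By \cite{MP} there is a rational elliptic surface with fibres
$I_6,I_3,I_2,I_1$, a zero section $O$ and a section $S$ of order six. For the
chains take the components of $I_6,I_3,I_2$ which miss $O$. The height of $S$
vanishes, so Shioda's formula \cite{Sh} reads
\[
2+2\,S\cdot O=\frac{i(6-i)}6+\frac{j(3-j)}3+\frac{l(2-l)}2 ,
\]
where $i,j,l$ number the components met by $S$. Hence $S\cdot O=0$, and the
three terms are $(\frac56,\frac23,\frac12)$, $(\frac43,\frac23,0)$ or
$(\frac32,0,\frac12)$. In the last two cases $3S$ or $2S$ would be a nonzero
torsion section with $i=j=l=0$, which the formula forbids. So $S$ meets an end
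of each chain. Blow down $O$ and let $N$ be the image of the fibre $I_1$.

In the other two cases we resolve a cyclic quotient of a surface containing an
invariant elliptic curve $\tilde S$ and an invariant cycle $\tilde N$.

{\bf Case $d=2$.} Let $g(x,y)=(y,-x)$ act on $\cp^1\times\cp^1$. The points
with nontrivial stabilizer are those of $\{0,\infty\}^2$, and the quotient has
singularities $A_1,A_3,A_3$. The curve
\[
\tilde S=\{x+iy+xy(x-iy)=0\}
\]
of bidegree $(2,2)$ is invariant and contains these four points. Its
discriminant with respect to $y$ is $x^4+6ix^2-1$, which has four simple roots,
so $\tilde S$ is smooth. If $x_0$ is a root, the line $L=\{x=x_0\}$ meets
$\tilde S$ in one point with multiplicity two. The four translates of $L$ form
the cycle $\tilde N=\{x=\pm x_0\}\cup\{y=\pm x_0\}$, which avoids
$\{0,\infty\}^2$.

{\bf Case $d=3$.} Let $g=\operatorname{diag}(1,e^{2\pi i/3},e^{4\pi i/3})$ act
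on $\cp^2$. The fixed points are the coordinate points, and they give three
$A_2$ singularities. The smooth cubic $\tilde S=\{xy^2+yz^2+zx^2=0\}$ is
invariant and contains the fixed points. They are not flexes, since the tangent
at each of them passes through another one. A flex tangent $L$ therefore
contains no fixed point. It follows that its three translates are distinct and
not concurrent, so they form a triangle $\tilde N$.

In both cases $g$ has order $k$, acts freely on $\tilde N$, and permutes its $k$
sides cyclically. The smooth curve $\tilde S$ meets each side only at a point of
tangency, so it avoids the corners. Let $S$ and $N$ be the proper transforms of
the images of $\tilde S$ and $\tilde N$ in the minimal resolution of the
quotient. This surface is rational and has $b_2=1+\sum(a_i-1)=10-d$. The curve
$N$ has one node, $N^2=\tilde N^2/k=d$, and $N$ meets $S$ as required.

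At a point with nontrivial stabilizer, $\tilde S$ is an axis in suitable
linearizing coordinates. So $S$ meets each chain transversely in an end
component. It is smooth and rational, being the quotient of an elliptic curve by
a group with fixed points. Finally $S^2=\tilde S^2/k-\sum(1-1/a_i)=d-2$.
\end{proof}

\begin{prop}\label{p:exist}
For $\G=\G_1,\G_2,\G_3$ the contact manifold $(Y_\G,\xi_\G)$ has an exact
$\Q$HD filling.
\end{prop}

\begin{proof}
In the surface of Lemma~\ref{l:dp} blow up $S\cap N$, and then $d$ more times
the point where the newest exceptional curve meets $N$. The first $d$ centres
lie on $S$ and the last does not. Afterwards $S^2=-2$ and $N^2=-1$. The first
$d$ exceptional curves form a chain of $(-2)$-curves which meets $S$ in an end
component. Together with $S$ and the three given chains they form a
configuration $B$ with graph $\G_d'$, disjoint from the odd cycle $N$. It has
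ten components and $b_2=11$, so Proposition~\ref{p:crit} applies.
\end{proof}

\subsection{The other graphs with central framing $-2$}

\begin{lem}\label{l:shape}
Let $\G\in\mathcal A\cup\mathcal B\cup\mathcal C$ be star-shaped with at least
four legs and central framing $-2$. Suppose that no leg with at least two
vertices begins with a $(-2)$-vertex, and that $\G\ne\G_1,\G_2,\G_3$. Then
$\G'$ consists of $\Phi_d$ and a fourth leg $C_0,C_1,\dots,C_\ell$, where
$C_0^2=-2$ and
\begin{equation}\label{e:T}
[-C_1^2,\dots,-C_\ell^2]=\frac{dp^2}{dpc-1},\qquad 0<c<p,\quad\gcd(p,c)=1 .
\end{equation}
The case $(d,p,c)=(1,2,1)$ is the graph $(2;2,3,6,\frac73)$.
\end{lem}

\begin{proof}
A vertex created by a blow-up never reaches valency four. So the first blow-up
is at the central vertex, whose framing becomes $-2$. Since $\G\ne\G_d$, there
is a second blow-up. It must be at the new leaf, because the central framing
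stays $-2$. The fourth leg is now $[2,1]$. Its first framing has to change, so
the third blow-up is at the edge between these two vertices. All later blow-ups
are at edges, because $\G$ is star-shaped.

The fourth leg of $\G$ is thus $[b_1+1,b_2,\dots,b_u,d+1,b'_v,\dots,b'_1]$,
where $[b_1,\dots,b_u,1,b'_v,\dots,b'_1]$ is a blow-up of $[2,1,2]$. We may
write $[b_1,\dots,b_u]=p/(p-c)$ and $[b'_1,\dots,b'_v]=p/c$. Expanding
determinants at the middle entry shows that the leg represents
$1+dp^2/(dp(p-c)+1)$. Its dual is as stated.
\end{proof}

For the rest of this section let $\G$ be as in Lemma~\ref{l:shape}, and assume
that $(Y_\G,\xi_\G)$ has a weak $\Q$HD filling. Let $Z\supset B$ be as in
Subsection~\ref{ss:cap}, and choose a compatible $J$ for which $B$ is
holomorphic. Let $S$ be the central curve and $A_i$ the other components of
$\Phi_d$. The fibre class
\[
T=kS+\sum n_iA_i
\]
is orthogonal to $K$ and to all components of $B$ except $C_0$, and
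$T\cdot C_0=k$. Put $\nu=\ell+1-d$. By \eqref{e:K2} we have $K^2=-\nu$.

We recall the standard model for the chains \eqref{e:T}; see
\cite[Proposition 3.11]{KSB} and \cite{Kaw}. Blow up a node of a fibre $I_d$,
and then repeatedly a node of the total transform which lies on the newest
exceptional curve. For a suitable sequence of $\nu\ge1$ blow-ups the result is a
cycle formed by the chain $C_1,\dots,C_\ell$ and the last exceptional curve $E$.
Let $E_1,\dots,E_\nu=E$ be the total transforms of the exceptional curves, and
let $F$ be the fibre class. Then
\begin{equation}\label{e:model}
F=pE+\sum_{i=1}^\ell m_iC_i\quad\text{with } m_1=c,\qquad\qquad
\sum_{i=1}^\nu E_i=F-E-\sum_{i=1}^\ell C_i .
\end{equation}
Modulo $F$, the components of the cycle span the negative definite lattice
$\Lambda^+=A_{d-1}\oplus\Z E_1\oplus\dots\oplus\Z E_\nu$, where $A_{d-1}$ is the
root lattice. The chain spans a sublattice $\Lambda$ of index $p$.

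\begin{lem}\label{l:E}
There is an embedded $J$-holomorphic $(-1)$-sphere $E\subset Z$, disjoint from
$\Phi_d$, whose intersection numbers with $C_1,\dots,C_\ell$ are those of the
model.
\end{lem}

\begin{proof}
The class $-T$ has negative area. By Theorem~\ref{t:sw}(1), $K+T$ is a sum of
irreducible $J$-holomorphic curves. Every such curve meets $T$ nonnegatively
and $T\cdot(K+T)=0$, so all the summands are orthogonal to $T$. Since
$K\cdot(K+T)=-\nu<0$, one of them, say $E$, has $K\cdot E<0$. It is not a
component of $B$, so it is disjoint from $\Phi_d$. Its class is not a multiple
of $T$, so $b_2^+=1$ gives $E^2<0$. By adjunction $E$ is an embedded
$(-1)$-sphere.

The components of $B$ other than $C_0$ span $T^\perp\subset H_2(Z;\Q)$. Hence
$E$ is the sum of a rational multiple of $T$ and an element $\bar E$ of the dual
lattice $\Lambda^*$, with $\bar E^2=K\cdot\bar E=-1$. The group
$\Lambda^*/\Lambda$ is cyclic of order $dp^2$, and $\bar E$ is isotropic for its
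nondegenerate $\Q/\Z$-valued form. As $d$ is squarefree, $\bar E$ lies in the
subgroup of order $p$, which is $\Lambda^+/\Lambda$.

The vectors of square $-1$ in $\Lambda^+$ are the $\pm E_i$. By adjunction $K$
restricts to $\Lambda$ as in the model, so $\bar E=E_i$ for some $i$. For
$i<\nu$ the class $E_i$ meets one curve of the chain negatively, namely the
proper transform of the $i$th exceptional curve. So $i=\nu$.
\end{proof}

After a small perturbation, the symplectic sphere $E$ meets $B$ transversely and
positively at smooth points of $B$. We now regard $F$ and the $E_i$ as classes
in $Z$. Blowing down $\nu$ times as in the model, away from $\Phi_d$, we get a
symplectic manifold $Z'$ with $b_2=10$ and canonical class $K'=K-\sum E_i$.
Modulo torsion write $T=tD$ with $D$ primitive and $t>0$, and put
\[
\sigma=D\cdot C_0=k/t,\qquad j=E\cdot C_0\ge0 .
\]

\begin{lem}\label{l:cases}
One of the following holds.
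\begin{enumerate}
\item[(I)] $K'$ is torsion, $j=0$, $c=1$ and $t=k$.
\item[(II)] $j=0$, $c=2$ and $t=k$.
\item[(III)] $j=1$, $(p,c)=(3,1)$ and $t=k/2$.
\item[(IV)] $j=1$, $(p,c)=(2,1)$ and $t=k$.
\end{enumerate}
In the last three cases $Z'$ is rational and $K'=-D$.
\end{lem}

\begin{proof}
The classes $F$ and $K'$ are orthogonal to $T^\perp$. So modulo torsion $F=xD$
and $K'=yD$ with $x,y\in\Z$. We intersect with $C_0$, using \eqref{e:model} and
$K\cdot C_0=0$:
\[
\sigma x=c+pj,\qquad \sigma y=-(c-1)-(p-1)j .
\]
If $y=0$, then $c=1$, $j=0$ and $\sigma=1$, which is (I).

Otherwise $y<0$, so $K'$ has negative area. By Theorem~\ref{t:sw}(2) and
$b_1=0$, the manifold $Z'$ is rational. Since $b_2(Z')=10$, it contains an
exceptional sphere, so $K'$ is primitive and $y=-1$. Then
$\sigma=(c-1)+(p-1)j$ divides $\sigma x-\sigma=j+1$. For $j=0$ this gives (II).
For $j\ge1$ and $p\ge3$ the inequality $\sigma\le j+1$ gives (III). For $p=2$ we
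have $c=1$ and $\sigma=j$, which gives (IV).
\end{proof}

\subsection{A cyclic cover}
The curves $A_i$ form three chains. These have small $\omega$-convex
neighbourhoods, bounded by the links of the rational double points of types
$A_{a_1-1}$, $A_{a_2-1}$, $A_{a_3-1}$ \cite{GS}. We choose them disjoint from $E$
and $C_0,\dots,C_\ell$. Let $Z^\circ$ be their complement, and consider the exact
sequence
\[
H_2(Z;\Z)\to H_2(Z,Z^\circ;\Z)\to H_1(Z^\circ;\Z)\to H_1(Z;\Z)\to0 .
\]
The second group is freely generated by normal disks to the $A_i$. Send the
$i$th disk to $n_i/t\in\Q/\Z$. This homomorphism vanishes on the image of
$H_2(Z;\Z)$, because $\sum n_iA_i=t(D-\sigma S)$ modulo torsion. Its image has
order $t$, because some $n_i$ equals $1$. Extend it to a homomorphism from the
finite group $H_1(Z^\circ;\Z)$ to $\Q/\Z$, and discard the primary components
for primes not dividing $t$. The image is a cyclic group $G$ whose order has the
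same prime divisors as $t$. In cases (II)--(IV) we have $H_1(Z;\Z)=0$, so
$|G|=t$.

Let $\hat Z^\circ$ be the associated connected $G$-cover. Each of its concave
boundary components is a standard sphere or the link of a rational double point
of type $A$. Fill these with small balls or minimal resolutions to get a closed
symplectic manifold $\hat Z$. The blow-downs $Z\to Z'$ lift to blow-downs
$\hat Z\to\hat Z'$. The pieces removed and inserted have trivial canonical class
and are bounded by rational homology spheres. Hence the rational canonical class
of $\hat Z'$ is the pull-back of $K'$.

\begin{prop}\label{p:obstruct}
If a graph as in Lemma~\ref{l:shape} has a weak symplectic $\Q$HD filling, then
$(d,p,c)=(1,2,1)$.
\end{prop}

\begin{proof}
Fix lifts to $\hat Z^\circ$ of the sphere $E$ and of the chain
$C_0\cup\dots\cup C_\ell$. Number the points where $E$ meets the chain by $u$,
with the $u$th point on $C_{i_u}$. Its lift to $\hat E$ lies on
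$g_u\hat C_{i_u}$ for some $g_u\in G$. For a character $\psi$ of $G$ put
\[
E^\psi=|G|^{-1/2}\sum_{g\in G}\overline{\psi(g)}\,g\hat E\in H_2(\hat Z;\C),
\]
and define $C_i^\psi$ in the same way. For the Hermitian intersection form,
classes belonging to different characters are orthogonal.

Let $-Q$ be the intersection matrix of $C_0,\dots,C_\ell$, and put
$n=\det Q>0$. The $C_i^\psi$ have Gram matrix $-Q$. The class $E^\psi$ has
square $-1$, and its product with $C_i^\psi$ is $\sum_{i_u=i}\psi(g_u)$. So the
component of $E^\psi$ orthogonal to all $C_i^\psi$ has square
\[
\Delta(\psi)=-1+\sum_{u,v}(Q^{-1})_{i_ui_v}\psi(g_u)\overline{\psi(g_v)}
=\Delta(1)-\sum_{u<v}(Q^{-1})_{i_ui_v}\,|\psi(g_u)-\psi(g_v)|^2 .
\]
For $i\le l$, the number $n(Q^{-1})_{il}$ is the product of the absolute values
of the determinants of the chains $C_0,\dots,C_{i-1}$ and
$C_{l+1},\dots,C_\ell$. By \eqref{e:T},
\[
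n(Q^{-1})_{00}=dp^2,\quad n(Q^{-1})_{01}=dpc-1,\quad
n(Q^{-1})_{0\ell}=1,\quad n(Q^{-1})_{1\ell}=2 .
\]
Modulo the chain, $E$ equals $F/p$. The class $F$ has square zero, is orthogonal
to $C_1,\dots,C_\ell$, and satisfies $F\cdot C_0=c+pj$. Hence
$n\Delta(1)=d(c+pj)^2$.

By Lemmas~\ref{l:E} and~\ref{l:cases}, $E$ meets the chain in a point of $C_1$,
in another point of $C_\ell$, and in $j\le1$ points of $C_0$. Choose $\hat E$ so
that the corresponding elements $g_u$ are $1$, $g$ and (if $j=1$) $h$. With
$\zeta=\psi(g)$ and $\theta=\psi(h)$ we obtain
\begin{equation}\label{e:Delta}
n\Delta(\psi)=d(c+pj)^2-2|1-\zeta|^2
-j\bigl((dpc-1)|1-\theta|^2+|\zeta-\theta|^2\bigr).
\end{equation}

{\bf Case I.} Since $t=k$, the meridian of the last curve on the $i$th leg of
$\Phi_d$ has order $a_i$ in $G$. So $\partial\hat Z^\circ$ consists of
$\sum|G|/a_i=|G|$ spheres. We have $\chi(Z^\circ)=12+\nu-\sum a_i=\ell+1$, and
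therefore
\[
\chi(\hat Z)=|G|(\ell+2),\qquad\chi(\hat Z')=|G|(d+1)>0 .
\]
The canonical class of $\hat Z'$ is torsion, so $b_1(\hat Z)=0$ by
Theorem~\ref{t:sw}(3). Thus $b_2(\hat Z)=|G|(\ell+2)-2$, and the $|G|(\ell+2)$
classes $E^\psi,C_i^\psi$ are linearly dependent. Their Gram matrix is singular,
so $\Delta(\psi)=0$ for some $\psi$. By \eqref{e:Delta} this means
$|1-\zeta|^2=d/2$. The left side is an algebraic integer, so $d=2$ and $\zeta$
has order six. But for $d=2$ the order of $G$ is a power of two, a
contradiction.

In the other three cases the canonical class of $\hat Z'$ has negative area, so
$b_2^+(\hat Z)=1$ by Theorem~\ref{t:sw}(2). Since $\Delta(1)>0$, it follows that
\begin{equation}\label{e:neg}
\Delta(\psi)\le0\quad\text{for every }\psi\ne1 .
\end{equation}
We shall use that $|1-e^{2\pi i/k}|^2=d$. Also, every element of $\Z/k$ is sent
to $1$ or to $e^{2\pi i/k}$ by some nontrivial character.

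{\bf Case II.} Choose $\psi\ne1$ with $|1-\zeta|^2\le d$. Then
$n\Delta(\psi)\ge4d-2d>0$, contradicting \eqref{e:neg}.

{\bf Case III.} Here $k$ is even, so $d\le2$. If $d=1$, then $|G|=3$ and every
squared distance in \eqref{e:Delta} is at most $3$. Thus
$n\Delta(\psi)\ge16-3(2+2+1)>0$ for all $\psi$. If $d=2$, then $|G|=2$, so two of
$1,\zeta,\theta$ coincide. Thus $n\Delta(\psi)\ge32-4(2+5)>0$ for all $\psi$.
Both contradict \eqref{e:neg}.

{\bf Case IV.} If $d=3$, then $|G|=3$ and $n\Delta(\psi)\ge27-3(2+5+1)>0$ for all
$\psi$. If $d=2$, then $|G|=4$, and we choose $\psi\ne1$ with
$\theta\in\{1,i\}$. For $\theta=1$ we get $n\Delta(\psi)=18-3|1-\zeta|^2\ge6$.
For $\theta=i$ we get $n\Delta(\psi)=12-2|1-\zeta|^2-|\zeta-i|^2$, which equals
$10,8,2,4$ for $\zeta=1,i,-1,-i$. All of these contradict \eqref{e:neg}. Only
$(d,p,c)=(1,2,1)$ remains.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:four}]
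The implication $(1)\Rightarrow(2)$ is clear. For $(3)\Rightarrow(1)$, the
graphs in $\mathcal{QHD}^4$ have $\Q$HD Milnor fibres \cite{SSW,BS}, which are
exact fillings, and the graphs $\G_d$ are covered by
Proposition~\ref{p:exist}.

Assume (2). If the central framing is less than $-2$, then
$\G\in\mathcal{QHD}^4$ by \cite[Theorem 1.6]{BS}. Suppose that it is $-2$ and
that $\G$ is none of the $\G_d$. By Theorem~\ref{t:ssw}, and because $\G$ is not
residual, Lemma~\ref{l:shape} applies. Proposition~\ref{p:obstruct} then gives
$\G=(2;2,3,6,\frac73)$, which is residual. This contradiction proves (3).

Finally, all framings of $\G_d'$ equal $-2$. By Lemma~\ref{l:stein} there is no
Stein $\Q$HD filling for $\G_d$, and hence no $\Q$HD smoothing.
\end{proof}

\end{document}
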